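\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Om{\Omega}
\def\om{\omega}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\io{\int_\Omega}
\def\fa{\mathfrak a}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cZ{\mathcal Z}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Convergence to equilibrium for self-gravitating gases]{On convergence to equilibrium for heat conducting self-gravitating gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes-Fourier-Poisson system in a thermally insulated three-dimensional container. We prove that every weak solution converges to a single equilibrium at an algebraic or exponential rate, although the equilibria may form continua. The data may be large and the gas may rotate. Furthermore, an equilibrium is shown to be nonlinearly stable if and only if it maximizes the entropy locally at fixed mass, energy and angular momentum. The proofs rest on a Lojasiewicz-Simon inequality for a Lagrangian whose multiplier is given by the mean temperature.
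\end{abstract}

\maketitle

\section{Introduction and the Model}

This paper concerns the Navier-Stokes-Fourier-Poisson system
\begin{equation}\label{NSFP}
\begin{split}
\pa_t\rho+\diver(\rho u)&=0,\\
\pa_t(\rho u)+\diver(\rho u\otimes u)+\nabla p&=\diver\T+\rho\nabla(K\rho+F),\\
\pa_ts+\diver(su)-\diver(\kappa(\theta)\nabla\log\theta)&=\sigma,
\end{split}
\end{equation}
for $t>0$ and $x\in\Om$, where $\Om\subset\R^3$ is a bounded domain of class $C^2$ with centroid at the origin. The unknowns are the density $\rho$, the absolute temperature $\theta$ and the velocity $u$ of a gas. The function $F=F(x)$ is an external potential, and
$$K\rho(x)=G\io\frac{\rho(y)}{|x-y|}\,dy,\qquad G\ge0,$$
is the gravitational potential of the gas itself. The viscous stress and the entropy production are
$$\T=\mu(\theta)\Big(\nabla u+\nabla u^{\sf T}-\frac23\diver u\,{\rm Id}\Big)+\eta(\theta)\diver u\,{\rm Id},\qquad
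\sigma=\frac{\T:\nabla u}{\theta}+\frac{\kappa(\theta)|\nabla\theta|^2}{\theta^2}.$$

We adopt the equations of state of \textsc{Feireisl \& Novotn\'y} \cite{FN} for a monatomic gas with radiation. With $Z=\rho\theta^{-3/2}$ and a constant $a>0$, the pressure and the internal energy and entropy \emph{per unit volume} are
$$p=\theta^{5/2}P(Z)+\frac a3\theta^4,\qquad e=\frac32\theta^{5/2}P(Z)+a\theta^4,\qquad s=\rho S(Z)+\frac{4a}3\theta^3,$$
where $S'(Z)=-\frac32Z^{-2}(\frac53P(Z)-ZP'(Z))$. Model cases are the ideal Fermi gas and $P(Z)=Z+Z^{5/3}$. The free energy $f=e-\theta s$ and the chemical potential $g=f_\rho$ obey the Gibbs relations
$$f_\theta=-s,\qquad e_\theta=\theta s_\theta,\qquad p_\rho=\rho g_\rho.$$
The wall, with outer normal $\nu$, is insulated, i.e.\ $\pa_\nu\theta=0$. For the velocity we impose either
\begin{equation}\label{bc}
u=0\quad\text{(no slip)}\qquad\text{or}\qquad u\cdot\nu=0,\ \ \T\nu\times\nu=0\quad\text{(complete slip)}.
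\end{equation}
Then the mass $M=\io\rho\,dx$ and the energy
$$E=\io\Big(\frac12\rho|u|^2+e(\rho,\theta)-\frac12\rho K\rho-\rho F\Big)dx$$
are conserved, whereas the entropy $\cS=\io s(\rho,\theta)\,dx$ is nondecreasing. Under complete slip, the angular momentum about each axis of symmetry of $\Om$ is conserved as well.

Thermodynamics predicts that such a closed system settles down to an equilibrium, and that the stable equilibria are the local maximizers of the entropy. The second statement underlies the theory of the gravothermal instability, see \textsc{Lynden-Bell \& Wood} \cite{LW} and the survey of \textsc{Chavanis} \cite{Cha}. Our aim is to derive both statements from \eqref{NSFP}.

Global weak solutions for large data were constructed in \cite[Chapter 3]{FN} and, with self-gravitation, by \textsc{Ducomet \& Feireisl} \cite{DF04,DF06}. In the absence of self-gravitation and rotation, $M$ and $E$ determine a unique equilibrium. \textsc{Feireisl \& Petzeltov\'a} \cite{FP07} proved that it attracts all weak solutions, see also \textsc{Feireisl \& Pra\v z\'ak} \cite{FPr}. \textsc{Feireisl, Lu \& Sun} \cite{FLS} obtained a similar result for a small potential and an almost constant wall temperature. Exponential rates for weak solutions are known for barotropic fluids. We refer to \textsc{Fang, Zi \& Zhang} \cite{FZZ} and \textsc{Peng \& Shi} \cite{PS}, and, for large external potentials, to \textsc{Kang, Peng \& Xiong} \cite{KPX} and \textsc{Song \& Xiong} \cite{SX}. In all these results the limit is known in advance. Self-gravitation destroys the convexity which is responsible for this. Indeed, there are data for which no equilibrium is isolated (Section \ref{stat}). To our knowledge, convergence of large weak solutions of \eqref{NSFP} has been an open problem for $G>0$.

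We shall prove that every weak solution converges, in a frame rotating with the gas, to one equilibrium (Theorem \ref{main}). The rate is at least algebraic. It is exponential if the limit is nondegenerate, and in particular in the setting of \cite{FP07,FPr}, where we know of no earlier rate. The entropy criterion turns out to be necessary and sufficient for nonlinear stability, also at degenerate equilibria (Theorem \ref{stab}).

The guiding idea is due to \textsc{Pr\"uss \& Wilke} \cite{PW}. For conserved Penrose-Fife systems they treated the conservation of energy as a nonlinear constraint, formed a Lagrangian with the mean inverse temperature as multiplier, and applied the inequality of \textsc{Lojasiewicz} \cite{Loj} and \textsc{Simon} \cite{Sim} to it. They work with strong solutions of bounded temperature, for which the dissipation controls the gradient of the Lagrangian at each instant. Here the solutions may be unbounded and may contain vacuum, so that the Lagrangian need not be differentiable along them. Moreover, $\sigma$ does not involve the density at all. We therefore attach a continuous, positive, isothermal comparison state to each unit time interval, and evaluate the Lagrangian there. The main step is to bound the distance to this state by the entropy production. As in \cite{FZZ,PS,KPX,SX}, information on the density is extracted from the momentum equation by means of the Bogovskii operator.

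Section \ref{weak} introduces weak solutions and the rotating frame. Section \ref{stat} treats the equilibria and the Lagrangian. The comparison states are constructed in Section \ref{small}, and the main theorems follow in Section \ref{asym}. Two technical proofs are postponed to the Appendix.

\section{Weak Solutions}\label{weak}

We write $|\cdot|_q$ for the norm of $L_q(\Om)$, $|\cdot|_-$ for the norm of the dual of $W^1_\infty(\Om)$, and $\bar w$ for the mean value of $w$ over $\Om$. The symbol $\approx$ stands for two-sided estimates with positive constants. Let
$$\fa:=\{\xi\in\R^3:\ u=\xi\times x\ \text{satisfies the chosen condition in \eqref{bc}}\}.$$
This space has dimension $0$, $1$ or $3$, and it is trivial in the no-slip case. The following hypotheses are in force throughout.
\begin{itemize}
\item[\textbf{(H1)}] $P\in C^1[0,\infty)$ is real analytic on $(0,\infty)$, $P(0)=0$, $P'>0$ on $[0,\infty)$, and
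$$0<\tfrac53P(Z)-ZP'(Z)\le CZ\quad(Z>0),\qquad\lim_{Z\to\infty}Z^{-5/3}P(Z)>0.$$
\item[\textbf{(H2)}] The functions $\mu,\eta,\kappa$ are continuous, $\mu\approx1+\theta$, $\kappa\approx1+\theta^3$ and $0\le\eta\le C(1+\theta)$. In the case of complete slip, $\eta\approx1+\theta$.
\item[\textbf{(H3)}] $F\in W^1_\infty(\Om)$ and $\nabla F\cdot(\xi\times x)=0$ for all $\xi\in\fa$.
\end{itemize}
Apart from analyticity, (H1) is the usual assumption of the existence theory. It implies $P'\approx1+Z^{2/3}$, $0<-S'\le C/Z$ and
\begin{equation}\label{const}
\begin{gathered}
p\approx e\approx\rho^{5/3}+\rho\theta+\theta^4,\qquad p_\rho=\tfrac23e_\rho\approx\theta+\rho^{2/3},\\
c\,\theta^3\le p_\theta,\,e_\theta\le C(\rho+\theta^3).
\end{gathered}
\end{equation}

A \emph{state} is a triple $(\rho,\theta,u)$ of measurable functions with $\rho\ge0$, $M>0$, $\theta>0$ a.e.\ and $\rho|u|^2,e,s\in L_1(\Om)$. A \emph{weak solution} with initial state $(\rho_0,\theta_0,u_0)$ is a family of states, defined for a.e.\ $t>0$, with the following properties.
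\begin{enumerate}
\item The density is weakly continuous from $[0,\infty)$ to $L_{5/3}(\Om)$ and $\rho(0)=\rho_0$. For each $T>0$ we have $u,\theta,\log\theta\in L_2(0,T;H^1_2(\Om))$ and $p\in L_q((0,T)\times\Om)$ with some $q>1$. The kinematic condition $u=0$, respectively $u\cdot\nu=0$, holds on $\pa\Om$.
\item The equation
$$\pa_tb(\rho)+\diver(b(\rho)u)+(\rho b'(\rho)-b(\rho))\diver u=0$$
holds for test functions in $C^1_c((0,\infty)\times\overline\Om)$, if $b(\rho)=\rho$ or if $b\in C^1[0,\infty)$ is eventually constant.
\item The momentum equation, with initial value $\rho_0u_0$, holds for all test fields in $C^1_c([0,\infty)\times\overline\Om)$ which satisfy the kinematic condition.
\item The energy equals its initial value $E_0$ for a.e.\ $t$.
\item The entropy agrees, at $t=0$ and for a.e.\ $t$, with a function $\cS$ such that $\cS(t_2)-\cS(t_1)\ge\int_{t_1}^{t_2}\io\sigma\,dx\,dt$ whenever $0\le t_1<t_2$.
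\end{enumerate}
Our results apply to every such solution, no matter how it was constructed. Statements which involve $\theta(t)$ or $u(t)$ are meant for $t$ outside a null set.

Next we remove the rotation by passing to Tisserand's mean axes. If $\fa=\{0\}$, this step is void and the vectors $J,j,\om,m$ below vanish. Define the angular momentum $J\in\fa$ and the inertia tensor $I(\rho):\fa\to\fa$ by
$$J\cdot\xi=\io\rho u\cdot(\xi\times x)\,dx,\qquad I(\rho)\xi\cdot\xi'=\io\rho\,(\xi\times x)\cdot(\xi'\times x)\,dx.$$
Testing the momentum equation with $\xi\times x$ shows that $J$ is constant, by (H3) and the antisymmetry of the kernel of $\nabla K$. By the continuity equation, $t\mapsto I(\rho(t))^{-1}J$ is locally Lipschitz. Let $Q(t)\in SO(3)$ solve
$$\dot Qx=(I(\rho)^{-1}J)\times Qx,\qquad Q(0)={\rm Id}.$$
These rotations leave $\Om$, $\fa$ and $F$ invariant. We set
$$j=Q^{\sf T}J,\qquad\om=Q^{\sf T}I(\rho)^{-1}J,\qquad v(t,x)=Q^{\sf T}u(t,Qx)-\om\times x,$$
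and from now on we write $\rho,\theta$ for $\rho(t,Qx),\theta(t,Qx)$. Then property (2) holds with $v$ in place of $u$, the expressions for $\T$ and $\sigma$ keep their form, and
\begin{equation}\label{frame}
\begin{gathered}
\pa_t(\rho v)+\diver(\rho v\otimes v)+2\rho\,\om\times v+\nabla p=\diver\T+\rho(\nabla\Psi-\dot\om\times x),\\
\om=I(\rho)^{-1}j,\qquad\frac{dj}{dt}=m:=j\times\om,\\
\Psi=\Psi[\rho,j]:=K\rho+F+\tfrac12|(I(\rho)^{-1}j)\times x|^2.
\end{gathered}
\end{equation}
The potential energy in this frame is
$$W(\rho,j):=-\io\Big(\frac12\rho K\rho+\rho F\Big)dx+\frac12j\cdot I(\rho)^{-1}j.$$
Its derivatives with respect to $\rho$ and $j$ are $-\Psi$ and $\om$. The state $U=(\rho,\theta,v,j)$ satisfies the constraints
\begin{equation}\label{adm}
\begin{gathered}
\io\rho\,dx=M,\qquad\io\Big(\frac12\rho|v|^2+e(\rho,\theta)\Big)dx+W(\rho,j)=E_0,\\
j\in\Sigma:=\{\xi\in\fa:|\xi|=|J|\},\qquad\io\rho v\cdot(\xi\times x)\,dx=0\quad(\xi\in\fa).
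\end{gathered}
\end{equation}
States with these properties are called \emph{admissible}.

We fix $M$, $E_0$, $|J|$ and a number $S_0>M\inf S$, and consider all weak solutions with these invariants and $\cS(0)\ge S_0$. Since $S$ is strictly decreasing, every weak solution belongs to such a class. The positive constants $c,C$ may depend on the class.

For a positive function $r\in C(\overline\Om)$ and a number $\Theta>0$ we use the relative energy of \cite{FN},
$$\cE(U|r,\Theta):=\io\Big(\frac12\rho|v|^2+h_1+h_2\Big)dx,$$
where
$$h_1:=f(\rho,\Theta)-f(r,\Theta)-g(r,\Theta)(\rho-r),\qquad h_2:=e(\rho,\theta)-\Theta s(\rho,\theta)-f(\rho,\Theta).$$
We also abbreviate
\begin{gather*}
\pi:=p(\rho,\Theta)-p(r,\Theta),\qquad H:=|h_1|_1^{1/2},\\
D:=|v|_{H^1_2}+|\nabla\theta|_2+|\nabla\log\theta|_2,\qquad A:=D+|\bar\theta-\Theta|.
\end{gather*}

\begin{prop}\label{apriori}
Let $U$ be admissible, and let $r$ and $\Theta$ take values in a fixed compact subset of $(0,\infty)$.
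\begin{enumerate}
\item We have $|\rho|_{5/3}+|\theta|_4+|\sqrt\rho\,v|_2+|I(\rho)^{-1}|\le C$ and $\cS(U)\le C$.
\item We have $h_1\approx\min\{|\rho-r|^2,|\rho-r|^{5/3}\}$, $|\rho-r|_{5/3}\le CH$, and
$$|\pi-p_\rho(r,\Theta)(\rho-r)|\le Ch_1,\qquad|\theta-\Theta|^2+|\theta-\Theta|^4\le Ch_2.$$
\item If in addition $\cS(U)\ge S_0$, $D<\infty$ and $v$ satisfies the kinematic condition, then $c\le\bar\theta\le C$ and
\begin{gather*}
|\rho v|_{6/5}+|\sqrt\rho\,v|_2\le CD,\qquad D^2\le C\io\sigma\,dx,\qquad\cE(U|r,\Theta)\le H^2+CA^2,\\
|\theta-\Theta|_6+|p(\rho,\theta)-p(\rho,\Theta)|_1+|e(\rho,\theta)-e(\rho,\Theta)|_1\le CA.
\end{gather*}
\end{enumerate}
\end{prop}

These estimates are verified in the Appendix. We shall often use them without comment.

\section{The Stationary Problem}\label{stat}

If no entropy is produced, then $v=0$ and $\theta$ is spatially constant. This suggests working on the manifold of isothermal states
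$$\cM:=\Big\{r\in C(\overline\Om):r>0,\ \io r\,dx=M\Big\}\times(0,\infty)\times\Sigma.$$
The energy constraint is not part of its definition. Following \cite{PW}, we build it into a Lagrangian whose multiplier is the inverse temperature of the state itself. For $z=(r,\Theta,k)\in\cM$ let
\begin{align*}
L(z)&:=\io s(r,\Theta)\,dx-\frac1\Theta\Big(\io e(r,\Theta)\,dx+W(r,k)-E_0\Big)\\
&\phantom{:}=\frac1\Theta\Big(E_0-\io f(r,\Theta)\,dx-W(r,k)\Big).
\end{align*}
The derivatives of $L$ with respect to $r$, $\Theta$ and $k$ are
\begin{equation}\label{grad}
-\frac{g(r,\Theta)-\Psi[r,k]}\Theta,\qquad\frac1{\Theta^2}\Big(\io e(r,\Theta)\,dx+W(r,k)-E_0\Big),\qquad-\frac{I(r)^{-1}k}\Theta.
\end{equation}
Hence the gradient along $\cM$ is measured by
$$N(z):=\osc_\Om\big(g(r,\Theta)-\Psi[r,k]\big)+\Big|\io e(r,\Theta)\,dx+W(r,k)-E_0\Big|+|k\times I(r)^{-1}k|.$$

An \emph{equilibrium} is a point $z_*=(\rho_*,\Theta_*,j_*)\in\cM$ with $N(z_*)=0$. Its entropy is $\cS_*:=L(z_*)$. The functions $\Psi_*:=\Psi[\rho_*,j_*]$ and $\rho_*$ are Lipschitz, and $\nabla p(\rho_*,\Theta_*)=\rho_*\nabla\Psi_*$. Thus $(\rho_*,\Theta_*,0,j_*)$ is a stationary solution of \eqref{frame}. In the original frame it is a weak solution which is at rest or rotates rigidly.

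\medskip
\noindent\emph{Remark:} Equilibria need not be isolated. Let $\Om=\{1<|x|<2\}$ with no slip, $F=0$ and $M=1$. Radial densities satisfy $K\rho\le G$, so radial states have energy greater than $-G/2$. A gas at rest with $\theta=1$, spread uniformly over a ball of radius $1/4$ in $\Om$, has energy $E_0\le C-G$. If $G$ is large, no equilibrium of this energy is radial. Each of them therefore lies on a continuum of rotated copies.
\medskip

We call $z_*$ \emph{nondegenerate} if the equilibria near $z_*$ form a manifold whose dimension is that of the kernel of the Hessian $L''(z_*)$. This includes the case of a trivial kernel.

\begin{prop}[Lojasiewicz-Simon inequality]\label{LS}
For each equilibrium $z_*$ there are $\alpha\in(0,\frac12]$ and $C>0$ such that
$$|L(z)-L(z_*)|^{1-\alpha}\le CN(z)$$
for all $z$ in a neighborhood of $z_*$ in $\cM$. If $z_*$ is nondegenerate, one may take $\alpha=\frac12$. For $G=0$ and $J=0$ every equilibrium is nondegenerate.
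\end{prop}

For the proof we again refer to the Appendix. The next proposition links $L$ to the entropy of an arbitrary admissible state. Put
$$\delta(U,z):=|\rho-r|_-+|j-k|,\qquad\dist(U,z):=\big(\cE(U|r,\Theta)+|j-k|^2\big)^{1/2}.$$
By Proposition \ref{apriori}, $\dist(U,z)$ controls $\delta(U,z)$, $|\rho-r|_{5/3}$, $|\theta-\Theta|_2$, $|\theta-\Theta|_4^2$ and $|\sqrt\rho\,v|_2$.

\begin{prop}
Let $U$ be admissible and $z=(r,\Theta,k)\in\cM$, with $r,\Theta$ as in Proposition \ref{apriori}. Then
\begin{equation}\label{LvsS}
|L(z)-\cS(U)|\le C\big(\dist(U,z)^2+N(z)^2\big).
\end{equation}
If $z_*$ is an equilibrium, then also
\begin{equation}\label{coerc}
\dist(U,z_*)^2\le2\Theta_*(\cS_*-\cS(U))+C\delta(U,z_*)^2.
\end{equation}
\end{prop}

\begin{proof}
Inserting the expression for $E_0$ from \eqref{adm} into $L$ gives
$$\Theta(L(z)-\cS(U))=\cE(U|r,\Theta)+\io g(r,\Theta)(\rho-r)\,dx+W(\rho,j)-W(r,k).$$
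We expand $W$ at $(r,k)$. Since $|j|=|k|$, we have $k\cdot(j-k)=-\frac12|j-k|^2$, and so
$$|I(r)^{-1}k\cdot(j-k)|\le C(N(z)+|j-k|)|j-k|.$$
As $\rho-r$ has mean zero, it follows that
\begin{multline*}
\Big|\Theta(L(z)-\cS(U))-\cE(U|r,\Theta)+\frac12\io(\rho-r)K(\rho-r)\,dx\Big|\\
\le CN(z)(|\rho-r|_1+|j-k|)+C\delta(U,z)^2.
\end{multline*}
This implies \eqref{LvsS}. The operator $K:L_{5/3}(\Om)\to C(\overline\Om)$ is compact. Hence Ehrling's lemma bounds the quadratic term on the left by $\frac12H^2+C|\rho-r|_-^2$. For $N(z)=0$ this yields \eqref{coerc}.
\end{proof}

Finally, \eqref{const} shows that $g(\cdot,\Theta)$ is an increasing diffeomorphism of $(0,\infty)$ onto $\R$. Given $\Phi\in C(\overline\Om)$ and $\Theta>0$, there is consequently exactly one positive $r\in C(\overline\Om)$ with
\begin{equation}\label{R}
g(r,\Theta)-\Phi={\rm const},\qquad\io r\,dx=M.
\end{equation}
We denote it by $\cR(\Phi,\Theta)$. Since the mass is continuous and strictly increasing in the constant, $\cR$ is continuous with values in $C(\overline\Om)$.

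\section{Small Entropy Production}\label{small}

A \emph{segment} is the restriction of a weak solution of our class, written in the rotating frame, to a time interval of length one. We always shift this interval to $[0,1]$ and set
$$\ep:=(\cS(1)-\cS(0))^{1/2},\qquad m_0:=\max_{[0,1]}|m|.$$
By Proposition \ref{apriori} and the continuity equation, for $0\le t'\le t\le1$,
\begin{equation}\label{kin1}
\int_0^1D^2\,dt\le C\ep^2,\qquad|\rho(t)-\rho(t')|_-+|\nabla K(\rho(t)-\rho(t'))|_{6/5}\le C\int_{t'}^tD\,d\tau.
\end{equation}
For the last term we have used that $\rho(t)-\rho(t')=-\diver\int_{t'}^t\rho v\,d\tau$ holds in $\R^3$ after extension by zero, together with the Calder\'on-Zygmund inequality. In particular $|\frac d{dt}I(\rho)|\le CD$. Differentiating $\om$ and $m$ and applying Gronwall's lemma, we get
\begin{equation}\label{kin2}
|\dot\om-I(\rho)^{-1}m|\le CD,\qquad|\dot m|\le C(|m|+D),\qquad m_0\le C(|m(t)|+\ep),
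\end{equation}
the last inequality for every $t\in[0,1]$. We shall use the time average
$$\av w:=\int_0^1\chi^2w\,dt,\qquad\chi(t):=\sqrt{30}\,t(1-t),$$
which is normalized so that $\av1=1$.

\begin{prop}\label{test}
Let $\ph\in H^1_2(0,1;L_6(\Om))\cap L_\infty(0,1;H^1_q(\Om))$ for all $q<\infty$, with $\ph=0$ on $\pa\Om$. Suppose that
$$|\nabla\ph|_{15}\le C,\qquad|\nabla\ph|_2\le C\lambda,\qquad|\pa_t\ph|_6\le C(D+\lambda)$$
for a bounded function $\lambda=\lambda(t)\ge0$. Then
$$\Big|\av{\io\big(p\diver\ph+\rho(\nabla\Psi-\dot\om\times x)\cdot\ph\big)\,dx}\Big|\le C\ep\big(\ep+\av{\lambda^2}^{1/2}\big).$$
\end{prop}

\begin{proof}
The functions $p$, $\T\in L_2(L_{4/3})$ and $\rho v\otimes v\in L_\infty(L_1)\cap L_1(L_{15/14})$ belong to $L_q((0,1)\times\Om)$ for some $q>1$, and $\rho v\in L_2(L_{6/5})$. By density we may therefore test \eqref{frame} with $\chi^2\ph$. The time derivative and the Coriolis force contribute at most $C\chi D(D+\lambda)$ at time $t$. Furthermore,
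\begin{gather*}
\io\rho|v|^2|\nabla\ph|\,dx\le|\rho|_{5/3}|v|_6^2|\nabla\ph|_{15}\le CD^2,\\
\io|\T||\nabla\ph|\,dx\le C|\nabla v|_2\big(|\nabla\ph|_2+|\theta-\bar\theta|_4|\nabla\ph|_4\big)\le CD(\lambda+D).
\end{gather*}
Now integrate in time and use \eqref{kin1}.
\end{proof}

We recall the Bogovskii operator $\cB$, see \textsc{Gei\ss ert, Heck \& Hieber} \cite{GHH}. It is linear, and for $w\in L_\infty(\Om)$ with $\bar w=0$ it satisfies $\diver\cB w=w$, $\cB w=0$ on $\pa\Om$, and
$$|\cB w|_{H^1_q}\le C_q|w|_q\quad(1<q<\infty),\qquad|\cB w|_6\le C|w|_{(H^1_{6/5})^*}.$$
Let $b\in C^1[0,\infty)$ be eventually constant and let $r\in L_\infty(\Om)$ be independent of time. The renormalized continuity equation and the embedding $H^1_{6/5}\hookrightarrow L_2$ give
\begin{equation}\label{bog}
|\pa_tb(\rho)|_{(H^1_{6/5})^*}+|\pa_t\cB w|_6\le CD\qquad\text{for}\quad w=b(\rho)-r-\overline{b(\rho)-r}.
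\end{equation}

We begin with a qualitative statement. The monotonicity argument in its proof is of the type used by \textsc{Feireisl \& Petzeltov\'a} \cite{FP99}.

\begin{prop}\label{comp}
Let $U_n$ be segments with $\ep_n\to0$. Then there is an equilibrium $z_*$ such that, along a subsequence,
\begin{equation}\label{conv}
\dist(U_n(t),z_*)\to0\quad\text{and}\quad\cS_n(t)\to\cS_*,\qquad\text{uniformly in }t.
\end{equation}
\end{prop}

\begin{proof}
We pass to subsequences without further mention.

(i) \emph{Weak limits.} By \eqref{kin1} there is $\rho_*\in L_{5/3}(\Om)$ such that $\rho_n(t)\rightharpoonup\rho_*$, uniformly in $t$. The operator $K$ is bounded from $L_{5/3}$ to $H^2_{5/3}\hookrightarrow H^1_{15/4}$. Hence $K\rho_n\to K\rho_*$ in $H^1_3(\Om)\cap C(\overline\Om)$, uniformly in $t$. By \eqref{frame} and \eqref{kin2}, $j_n\to j$ and $\om_n\to\om=I(\rho_*)^{-1}j$ uniformly, $\dot\om_n\to\dot\om$ in $L_2(0,1)$, and $dj/dt=j\times\om$. In particular, $W(\rho_*,j(t))$ does not depend on $t$.

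(ii) \emph{The limit density is bounded.} The functions $\av{p(\rho_n,\theta_n)}$ converge weakly-$*$ to a measure $\tilde p$ on $\Om$, and $\tilde p\ge c\rho_*^{5/3}$ by convexity. Proposition \ref{test} with $\lambda=1$ gives
$$\nabla\tilde p=\rho_*\av{\nabla\Psi[\rho_*,j]-\dot\om\times x}.$$
The right side is in $L_{15/13}$. So $\tilde p\in H^1_{15/13}\hookrightarrow L_{15/8}$ and $\rho_*\in L_{25/8}$. Since $25/8>3$, the field $\nabla K\rho_*$ is bounded. Then $\tilde p\in H^1_{25/8}\hookrightarrow L_\infty$, and thus $\rho_*\in L_\infty(\Om)$.

(iii) \emph{Strong convergence.} Choose a concave, nondecreasing, eventually constant function $b\in C^1[0,\infty)$ with $b(\rho)=\rho$ for $\rho\le|\rho_*|_\infty+2$. For $0\le r\le|\rho_*|_\infty+1$, the number $b(\rho)-r$ has the sign of $\rho-r$, and
\begin{equation}\label{b}
|b(\rho)-r|\approx\min\{1,|\rho-r|\}.
\end{equation}
By \eqref{bog}, $b(\rho_n(t))\rightharpoonup\tilde\rho$ in $L_4(\Om)$, uniformly in $t$, where $\tilde\rho$ is independent of time and $0\le\tilde\rho\le\rho_*$. Define $w_n$ as in \eqref{bog} with $r=\tilde\rho$. Then $\cB w_n\to0$ uniformly, because $H^1_4$ embeds compactly into $C(\overline\Om)$. We apply Proposition \ref{test} with $\ph=\cB w_n$ and $\lambda=1$. Since the pressure is bounded in $L_1(\Om)$, we find
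$$\av{\io p(\rho_n,\theta_n)(b(\rho_n)-\tilde\rho)\,dx}\to0.$$
Here $\theta_n$ may be replaced by $\bar\theta_n$, at the cost of an error $O(\ep_n)$. The same limit holds with $p(\tilde\rho,\bar\theta_n)$ as the first factor, since these functions range in a compact subset of $L_2(\Om)$. Subtracting, and using $p_\rho\ge c\rho^{2/3}$ and \eqref{b}, we obtain
$$\av{\io|\rho_n-\tilde\rho|^{5/3}\min\{1,|\rho_n-\tilde\rho|\}\,dx}\to0.$$
Therefore $\tilde\rho=\rho_*$, and for a.e.\ $t$ we have $\rho_n(t)\to\rho_*$ in $L_{5/3}(\Om)$ and $D_n(t)\to0$.

(iv) \emph{The limit is an equilibrium.} For such $t$, every limit point $\Theta_*$ of $\bar\theta_n(t)$ is positive and satisfies
$$\io e(\rho_*,\Theta_*)\,dx+W(\rho_*,j(t))=E_0.$$
As $e_\theta>0$, this determines $\Theta_*$ independently of $t$. Hence $p(\rho_n,\theta_n)\to p(\rho_*,\Theta_*)$ in $L_1((0,1)\times\Om)$. Proposition \ref{test} with smooth test fields gives
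$$\nabla p(\rho_*,\Theta_*)=\rho_*\big(\nabla\Psi[\rho_*,j(t)]-\dot\om(t)\times x\big).$$
Consequently $p_0:=p(\rho_*,\Theta_*)-\frac a3\Theta_*^4\ge c\rho_*$ is Lipschitz with $|\nabla p_0|\le Cp_0$. Since $\Om$ is connected and $p_0\not\equiv0$, the function $\log p_0$ is bounded. Thus $\rho_*$ is Lipschitz and strictly positive. Division by $\rho_*$ shows that $\dot\om\times x$ is a gradient. Its curl is $2\dot\om$, so $\dot\om=0$. It follows that $j=j_*$ is constant, $j_*\times\om=0$, and $z_*=(\rho_*,\Theta_*,j_*)$ is an equilibrium.

(v) \emph{Uniformity.} By Proposition \ref{apriori}, $\dist(U_n(t),z_*)\to0$ for a.e.\ $t$. For these $t$, \eqref{LvsS} yields $\cS_n(t)\to\cS_*$. This convergence is uniform on $[0,1]$, since $\ep_n\to0$. By (i), $\delta(U_n(t),z_*)\to0$ uniformly as well, and \eqref{coerc} completes the proof.
\end{proof}

We now come to the central estimate. The \emph{comparison state} of a segment is the point $z=(r,\Theta,k)\in\cM$ defined by
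$$\Theta:=\av{\bar\theta},\qquad k:=j(0),\qquad\hat\Psi:=\Psi[\av\rho,k],\qquad r:=\cR(\hat\Psi,\Theta).$$
In other words, $r$ is the hydrostatic density at the mean temperature in the frozen potential $\hat\Psi$. In particular
\begin{equation}\label{hydro}
\nabla p(r,\Theta)=r\nabla\hat\Psi.
\end{equation}

\begin{prop}\label{key}
Let $U_n$ be segments which satisfy \eqref{conv}, and let $z_n$ be their comparison states. Then $z_n\to z_*$ in $\cM$. There is $C>0$ such that, for all large $n$,
$$N(z_n)+m_{0,n}\le C\ep_n,\qquad\sup_{t\in[0,1]}|L(z_n)-\cS_n(t)|\le C\ep_n^2.$$
\end{prop}

\begin{proof}
We drop the index $n$. Constants may depend on $z_*$, and $o(1)$ denotes quantities which tend to zero as $n\to\infty$, uniformly in $t$ and $x$. The functions $h_1,\pi,H,A$ refer to the comparison state.

The convergence $z\to z_*$ follows from \eqref{conv} and the continuity of $\cR$. Hence $H=o(1)$ and $|\nabla(\Psi-\Psi_*)|_3=o(1)$. With the positive Lipschitz function $p_\rho^*:=p_\rho(\rho_*,\Theta_*)$ we have
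\begin{equation}\label{taylor}
|\pi-p_\rho^*(\rho-r)|\le o(1)|\rho-r|+Ch_1.
\end{equation}
Moreover, \eqref{kin1} and $|j-k|\le m_0$ imply
\begin{equation}\label{psi}
|\nabla(\Psi-\hat\Psi)|_{6/5}\le C(\ep+m_0).
\end{equation}

(i) \emph{The mean temperature.} We use the energy constraint. Note that $e(\rho,\Theta)-e(r,\Theta)=\frac32\pi$ and
$$\frac12\io(\rho K\rho-rKr)\,dx=\io(\rho-r)K\rho_*\,dx+o(1)H.$$
The kinetic energy and $|e(\rho,\theta)-e(\rho,\bar\theta)|_1$ are bounded by $CD$. Thus \eqref{adm} and \eqref{taylor} give
$$\io\big(e(\rho,\bar\theta)-e(\rho,\Theta)\big)\,dx=\ell(t)+O(D)+o(1)H,$$
where
$$\ell(t)={\rm const}+\io\rho\Big(K\rho_*+F-\frac32p_\rho^*\Big)dx-\frac12j\cdot I(\rho)^{-1}j.$$
By \eqref{kin1} and $\om\cdot m=0$ we have $|\dot\ell|\le CD$, so that $\ell(t)=\ell(0)+O(\ep)$. By \eqref{const}, the left side equals $(\bar\theta-\Theta)/\beta(t)$ with $\beta\approx1$. Therefore
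$$\bar\theta-\Theta=\beta\,\ell(0)+O(\ep+D)+o(1)H.$$
Our choice of $\Theta$ makes the average of the left side vanish. This gives $|\ell(0)|\le C\ep+o(1)\av H$, and we conclude that
\begin{equation}\label{estA}
\av{A^2}\le C\ep^2+o(1)\av{H^2}.
\end{equation}

(ii) \emph{The forces.} Let $\ph=\psi/\rho_*$, where $\psi$ vanishes on $\pa\Om$. We subtract \eqref{hydro} and use $\nabla\rho_*/\rho_*=\nabla\Psi_*/p_\rho^*$ to obtain
\begin{multline}\label{force}
\io\big(p\diver\ph+\rho(\nabla\Psi-\dot\om\times x)\cdot\ph\big)\,dx\\
=\io\frac\pi{\rho_*}\diver\psi\,dx-\io\frac\rho{\rho_*}(\dot\om\times x)\cdot\psi\,dx+T_1+T_2+T_3,
\end{multline}
with
\begin{gather*}
T_1=\io\big(p(\rho,\theta)-p(\rho,\Theta)\big)\diver\ph\,dx,\qquad T_2=\io\frac r{\rho_*}\nabla(\Psi-\hat\Psi)\cdot\psi\,dx,\\
T_3=\io\Big((\rho-r)\nabla(\Psi-\Psi_*)+\Big(\rho-r-\frac\pi{p_\rho^*}\Big)\nabla\Psi_*\Big)\cdot\ph\,dx.
\end{gather*}
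On the set $\{|\rho-r|\le1\}$ the $L_2$-norm of $\rho-r$ is at most $CH$. On the complement its $L_{5/3}$-norm is at most $CH^{6/5}$. H\"older's inequality with exponents $(2,3,6)$ and $(\frac53,3,15)$, together with \eqref{taylor}, yields
\begin{equation}\label{T3}
|T_3|\le o(1)\big(H|\psi|_6+H^{6/5}|\psi|_{15}\big)+CH^2|\psi|_\infty.
\end{equation}

(iii) \emph{The precession.} Fix $\zeta\in C_c^\infty(\Om)$ with $\io\zeta\,dx=1$, and let $\psi=\curl(\zeta m(t))$. By \eqref{kin2}, Proposition \ref{test} applies with $\lambda=m_0$. We have $\diver\psi=0$ and $\io(\dot\om\times x)\cdot\psi\,dx=2\dot\om\cdot m$. Using \eqref{kin2} once more, we get
$$\io\frac\rho{\rho_*}(\dot\om\times x)\cdot\psi\,dx\ge c|m|^2-CDm_0-o(1)m_0^2.$$
As $\psi$ is solenoidal, the factor $r/\rho_*$ in $T_2$ may be replaced by $r/\rho_*-1=o(1)$. Hence, by \eqref{psi} and \eqref{T3},
$$|T_1|\le CAm_0,\qquad|T_2|\le o(1)(\ep+m_0)m_0,\qquad|T_3|\le o(1)Hm_0.$$
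It follows that
$$\av{|m|^2}\le C\ep^2+Cm_0(\ep+\av A)+o(1)m_0(m_0+\av H).$$
We combine this with $m_0^2\le C(\av{|m|^2}+\ep^2)$, Young's inequality and \eqref{estA}, and find
\begin{equation}\label{estm}
m_0^2\le C\ep^2+o(1)\av{H^2}.
\end{equation}

(iv) \emph{The density.} Let $b$ be as in \eqref{b}, define $w$ by \eqref{bog}, and put $\psi=\cB w$. Since $0\le\rho-b(\rho)\le Ch_1$ and $\bar\rho=\bar r$, the mean value of $b(\rho)-r$ is $O(H^2)$. By \eqref{b}, $|w|_\infty\le C$ and $|w|_q\le C_qH^{2/q}$ for $2\le q<\infty$. The choices $q=2,\frac52,4$ and Sobolev embedding give
$$|\psi|_{H^1_2}\le CH,\qquad|\psi|_{15}\le CH^{4/5},\qquad|\psi|_\infty\le CH^{1/2}.$$
In view of \eqref{bog}, Proposition \ref{test} applies with $\lambda=H$. By \eqref{const} and \eqref{b} we have $\pi(b(\rho)-r)\ge ch_1$, while $|\pi|_1\le CH$. Thus
$$\io\frac\pi{\rho_*}\diver\psi\,dx\ge cH^2-CH^3.$$
The second term on the right of \eqref{force} is bounded by $C(m_0+D)H$. Furthermore, $|T_2|\le C(\ep+m_0)H$ by \eqref{psi}, and $|T_3|\le o(1)H^2$ by \eqref{T3}. For $T_1$ we set $\tau=|\theta-\Theta|$ and note that
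$$|p(\rho,\theta)-p(\rho,\Theta)|\le C(\tau+|\rho-r|\tau+\tau^4).$$
Since $|\diver\ph|_2\le CH$, $|\diver\ph|_\infty\le C$ and $|\tau|_4\le C\min\{1,A\}$, this implies
$$|T_1|\le C\big(|\tau|_2H+|\rho-r|_{5/3}|\tau|_{5/2}+|\tau|_4^4\big)\le CA(H+A).$$
Altogether we get $\av{H^2}\le C(\ep^2+m_0^2+\av{A^2})$ for large $n$. Together with \eqref{estA} and \eqref{estm}, this proves
\begin{equation}\label{all}
\av{H^2}+\av{A^2}+m_0^2\le C\ep^2.
\end{equation}

(v) \emph{Conclusion.} By \eqref{all}, $|\av\rho-r|_{5/3}\le C\av H\le C\ep$. By \eqref{R}, the first term of $N(z)$ equals $\osc(\Psi[\av\rho,k]-\Psi[r,k])\le C\ep$. By \eqref{adm}, the second term is at most $C(H+A+m_0)$ for a.e.\ $t$, hence at most $C\ep$. The third one is at most $|m(0)|+C|r-\rho(0)|_-\le C\ep$. So $N(z)\le C\ep$.

Finally, $\dist(U,z)^2\le H^2+CA^2+m_0^2$. Averaging \eqref{LvsS} gives $|L(z)-\av\cS|\le C\ep^2$, and $\cS$ varies by $\ep^2$ on $[0,1]$.
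\end{proof}

Let $\cZ$ be the set of equilibria with entropy at least $S_0$, and let $\cC:=L(\cZ)$. The results of this section combine to the following inequality between entropy and entropy production, in which no smallness is assumed.

\begin{thm}\label{EEP}
The set $\cZ$ is compact in $\cM$, and $\cC$ is finite. There are $\alpha_0\in(0,\frac12]$ and $C>0$ such that every segment satisfies
$$\dist(y,\cC)^{1-\alpha_0}+m_0\le C\ep\qquad\text{for all }y\in[\cS(0),\cS(1)].$$
\end{thm}

\begin{proof}
Points of $\cZ$ define segments with $\ep=0$ and are their own comparison states. Hence $\cZ$ is compact, by Propositions \ref{comp} and \ref{key}. Cover it by finitely many open neighborhoods from Proposition \ref{LS}, and let $\alpha_0$ be the smallest of the exponents. In each of these neighborhoods $L$ is constant on $\cZ$, so $\cC$ is finite.

Since the entropy is bounded, every solution has segments with $\ep\to0$. Thus $\cC\neq\emptyset$ as soon as our class contains a solution, and the left side of the asserted inequality is bounded. If the inequality failed, there would be segments $U_n$ and numbers $y_n$ for which the left side exceeds $n\ep_n$. Then $\ep_n\to0$, and we may assume \eqref{conv} with $z_*\in\cZ$. Propositions \ref{key} and \ref{LS} give $m_{0,n}\le C\ep_n$ and
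$$|y_n-L(z_*)|\le C\ep_n^2+|L(z_n)-L(z_*)|\le C\ep_n^{1/(1-\alpha_0)}$$
for large $n$, which is a contradiction.
\end{proof}

\section{Asymptotic Behavior}\label{asym}

Let $U$ be a weak solution of our class, and put $\ep_n:=(\cS(n+1)-\cS(n))^{1/2}$. The interval $[\cS(n),\cS(n+1)]$ has length $\ep_n^2$. Hence \eqref{kin1} and Theorem \ref{EEP} give
$$\int_n^{n+1}(D+|m|)\,dt\le C\ep_n\le C\int_{\cS(n)}^{\cS(n+1)}\dist(y,\cC)^{\alpha_0-1}\,dy.$$
We sum over $n$. Since $\cC$ is finite, the result is
\begin{equation}\label{length}
\int_0^n(D+|m|)\,dt\le C(\cS(n)-\cS(0))^{\alpha_0}.
\end{equation}
On the other hand, by \eqref{frame} and \eqref{kin1},
\begin{equation}\label{cauchy}
|\rho(t)-\rho(t')|_-+|j(t)-j(t')|\le C\int_{t'}^t(D+|m|)\,d\tau,\qquad0\le t'\le t.
\end{equation}
This leads to our main result.

\begin{thm}\label{main}
Assume (H1)-(H3), let $G\ge0$, and impose either of the conditions \eqref{bc}. For every weak solution of \eqref{NSFP} there is an equilibrium $z_*=(\rho_*,\Theta_*,j_*)$ such that, in the rotating frame,
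$$\rho(t)\to\rho_*\ \text{in }L_{5/3}(\Om),\qquad\theta(t)\to\Theta_*\ \text{in }L_4(\Om),\qquad\sqrt\rho\,v(t)\to0\ \text{in }L_2(\Om),$$
and $j(t)\to j_*$ as $t\to\infty$. Moreover,
$$\int_0^\infty\big(|v|_{H^1_2}+|\nabla\theta|_2\big)\,dt<\infty.$$
If $\alpha$ is the exponent of Proposition \ref{LS} at $z_*$, then, with constants depending on the solution,
$$\dist(U(t),z_*)\le\begin{cases}C(1+t)^{-\alpha/(1-2\alpha)},&\alpha<\frac12,\\ Ce^{-ct},&\alpha=\frac12.\end{cases}$$
In particular, the convergence is exponential if $z_*$ is nondegenerate, which is always the case for $G=0$ and $J=0$.
\end{thm}

For $J=0$, and hence in the no-slip case, the rotating frame is the original one and $v=u$.

\begin{proof}
The entropy is bounded, so \eqref{length} shows that $D+|m|\in L_1(\R_+)$. By \eqref{cauchy}, $\rho(t)$ converges with respect to $|\cdot|_-$, and $j(t)$ converges too. Apply Proposition \ref{comp} to any subsequence of the segments on $[n,n+1]$. The components $\rho_*$ and $j_*$ of the resulting equilibrium must be the limits just found, and they determine $\Theta_*$ through the energy constraint. Hence \eqref{conv} holds for the whole sequence, i.e.\ $\dist(U(t),z_*)\to0$.

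Let $\gamma_n:=\cS_*-\cS(n)\searrow0$. Propositions \ref{key} and \ref{LS} give, for large $n$,
$$\gamma_n^{2(1-\alpha)}\le C\ep_n^2=C(\gamma_n-\gamma_{n+1}).$$
If $\alpha=\frac12$, then $\gamma_n$ decays exponentially. If $\alpha<\frac12$, then $\gamma_{n+1}^{2\alpha-1}-\gamma_n^{2\alpha-1}\ge c$ as long as $\gamma_{n+1}>0$, and so $\gamma_n\le Cn^{-1/(1-2\alpha)}$. In both cases, whenever $\gamma_n>0$,
$$\ep_n\le C\gamma_n^{\alpha-1}(\gamma_n-\gamma_{n+1})\le C(\gamma_n^\alpha-\gamma_{n+1}^\alpha).$$
Thus \eqref{cauchy} yields $\delta(U(t),z_*)\le C\gamma_n^\alpha$ for $t\ge n$. By \eqref{coerc}, the same bound holds for $\dist(U(t),z_*)$.
\end{proof}

We turn to stability. Perturbations are taken among the admissible states, that is, at fixed $M$, $E_0$ and $|J|$. We call an equilibrium $z_*$ a \emph{local entropy maximizer} if $\cS(U)\le\cS_*$ for all admissible $U$ with $\dist(U,z_*)$ sufficiently small. The maximum need not be strict.

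\begin{thm}\label{stab}
Assume (H1)-(H3) and let $z_*$ be an equilibrium.
\begin{enumerate}
\item If $z_*$ is a local entropy maximizer, then there are $\beta_0,\alpha_0,C>0$ such that every weak solution with admissible initial state $U_0$ and $\beta:=\dist(U_0,z_*)\le\beta_0$ satisfies
$$\dist(U(t),z_*)\le C\beta^{2\alpha_0},\qquad t>0.$$
\item Otherwise there is $\beta_0>0$, and there are admissible states $U_0$ with $\dist(U_0,z_*)$ arbitrarily small, such that every weak solution starting from $U_0$ satisfies
$$\liminf_{t\to\infty}\dist(U(t),z_*)\ge\beta_0.$$
\end{enumerate}
\end{thm}

\begin{proof}
Choose $S_0$ with $M\inf S<S_0<\cS_*$, and write $\delta(t):=\delta(U(t),z_*)$. This function is continuous by \eqref{cauchy}.

(1) We have $\delta(0)\le C\beta$. By \eqref{LvsS}, $\cS(0)\ge\cS_*-C\beta^2\ge S_0$ for small $\beta$. As the entropy is nondecreasing, \eqref{coerc} gives
\begin{equation}\label{st}
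\dist(U(t),z_*)\le C(\beta+\delta(t)).
\end{equation}
Fix $\delta_0>0$ so small that $\beta,\delta(t)\le\delta_0$ implies $\cS(U(t))\le\cS_*$. Let $[0,t_1)$ be the maximal interval on which $\delta<\delta_0$. On this interval $\cS(t)-\cS(0)\le C\beta^2$.

Let $t<t_1$ and let $n$ be its integer part. By \eqref{length}, $\int_0^n(D+|m|)\,d\tau\le C\beta^{2\alpha_0}$. Moreover $\int_n^tD\,d\tau\le C\beta$. We also have $|m(n)|\le C\beta$. This follows from Theorem \ref{EEP} if $n\ge1$, and from $|m(0)|\le C\delta(0)$ if $n=0$. By \eqref{kin2}, $|m|\le C\beta$ on $[n,t]$. Now \eqref{cauchy} shows that $\delta(t)\le C\beta^{2\alpha_0}$. For small $\beta$ this forces $t_1=\infty$, and \eqref{st} gives the claim.

(2) By Theorem \ref{EEP}, the set $\cZ_+:=\{z\in\cZ:L(z)>\cS_*\}$ is compact. An equilibrium is determined by its first and third components. Hence $|r-\rho_*|_-+|k-j_*|\ge c$ for all $(r,\Theta,k)\in\cZ_+$. By assumption there are admissible states $U_0$, arbitrarily close to $z_*$, with $\cS(U_0)>\cS_*$. By Theorem \ref{main}, each weak solution starting from such a state converges to a point of $\cZ_+$. Thus $\lim_{t\to\infty}\delta(t)\ge c$, and it remains to recall that $\delta(t)\le C\dist(U(t),z_*)$.
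\end{proof}

\section{Appendix}

\noindent\emph{Proof of Proposition \ref{apriori}}

(1) Since $|K\rho|_\infty\le C|\rho|_{5/3}$, we have $W(\rho,j)\ge-C(1+|\rho|_{5/3})$. The bounds for $\rho$, $\theta$ and $\sqrt\rho\,v$ follow from \eqref{adm} and \eqref{const}. The tensor $I(\rho)$ is positive definite and depends weakly continuously on $\rho$. It is therefore uniformly positive on the weakly compact set of nonnegative densities with mass $M$ and $|\rho|_{5/3}\le C$. For each $Z_0>0$, the bound $0<-S'\le C/Z$ gives $S(Z)\le S(Z_0)+CZ_0/Z$. By interpolation between $L_1$ and $L_4$,
\begin{equation}\label{ent}
\cS(U)\le MS(Z_0)+C\io(Z_0\theta^{3/2}+\theta^3)\,dx\le MS(Z_0)+C(Z_0\bar\theta^{5/6}+\bar\theta^{1/3}).
\end{equation}
In particular $\cS(U)\le C$.

(2) We have $f_{\rho\rho}(\rho,\Theta)=p_\rho/\rho\approx\rho^{-1}+\rho^{-1/3}$, and two integrations give the equivalence for $h_1$. Hence $H\le C$ and $|\rho-r|_{5/3}\le C(H+H^{6/5})\le CH$. The estimate for $\pi$ follows from Taylor's formula if $r/2\le\rho\le2r$. For all other $\rho$ it follows from $h_1\approx1+\rho^{5/3}$. Next,
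$$h_2=\int_\Theta^\theta\Big(1-\frac\Theta\tau\Big)e_\theta(\rho,\tau)\,d\tau,$$
so that, by \eqref{const},
\begin{equation}\label{h2}
c(|\theta-\Theta|^2+|\theta-\Theta|^4)\le h_2\le C\Big(\rho(\theta-\Theta)\log\frac\theta\Theta+|\theta-\Theta|^2+|\theta-\Theta|^4\Big).
\end{equation}

(3) Choosing $Z_0$ with $MS(Z_0)<S_0$ in \eqref{ent}, we obtain $\bar\theta\ge c$. The bounds for $\rho v$ and $\sqrt\rho\,v$ follow from $|\rho|_{3/2}\le C$ and $H^1_2\hookrightarrow L_6$.

By (H2), $\sigma$ dominates $|\nabla\theta|^2+|\nabla\log\theta|^2$ and the square of the trace-free part of $\nabla v+\nabla v^{\sf T}$. In the no-slip case an integration by parts gives $|v|_{H^1_2}^2\le C\io\sigma\,dx$. Under complete slip, $\sigma$ dominates $|\nabla v+\nabla v^{\sf T}|^2$. A rigid velocity field which is tangent to $\pa\Om$ generates isometries of $\Om$. It therefore vanishes at the centroid and has the form $\xi\times x$ with $\xi\in\fa$. By Korn's inequality there is $\xi\in\fa$ with $|v-\xi\times x|_{H^1_2}^2\le C\io\sigma\,dx$. By \eqref{adm},
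$$I(\rho)\xi\cdot\xi=-\io\rho(v-\xi\times x)\cdot(\xi\times x)\,dx,$$
and so $|\xi|\le C|v-\xi\times x|_6$. Thus $D^2\le C\io\sigma\,dx$ in both cases.

The Poincar\'e-Sobolev inequality gives $|\theta-\Theta|_6\le CA$. By \eqref{const}, the differences of $p$ and of $e$ are pointwise at most $C(1+\rho+\theta^3)|\theta-\Theta|$, and the first factor is bounded in $L_{4/3}$. This proves the two estimates in $L_1$.

Finally, the set $\{\theta\ge\bar\theta/2\}$ has measure at least $c$, since $\bar\theta\ge c$ and $|\theta|_4\le C$. On this set $|\log(\theta/\Theta)|\le C|\theta-\Theta|$. Another application of the Poincar\'e-Sobolev inequality yields $|\log(\theta/\Theta)|_6\le CA$. Now \eqref{h2}, $|\rho|_{3/2}\le C$ and $|\theta-\Theta|_4\le C$ imply $|h_2|_1\le CA^2$, and the estimate for $\cE$ follows. \qed

\medskip
\noindent\emph{Proof of Proposition \ref{LS}}

We use the reduction of \textsc{Simon} \cite{Sim}, see also \textsc{Chill} \cite{Chi}. The set $\Sigma$ is either finite or a two-dimensional sphere. Hence there are analytic coordinates on $\cM$, centered at $z_*$, in the Banach space
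$$X=\{\phi\in C(\overline\Om):\bar\phi=0\}\times\R^l,\qquad l\in\{1,3\}.$$
Let $\cG$ be the gradient of $L$ for the scalar product of $L_2(\Om)\times\R^l$. By (H1) and \eqref{grad}, the maps $L:X\to\R$ and $\cG:X\to X$ are analytic near $0$, and $|\cG(z)|_X\approx N(z)$ there.

The operator $\cG'(0)$ is symmetric. Since $g_\rho(\rho_*,\Theta_*)>0$, the map $\phi\mapsto g_\rho\phi-\overline{g_\rho\phi}$ is an isomorphism of the first factor of $X$. All other contributions to $\cG'(0)$ are compact, so $\cG'(0)$ is a Fredholm operator of index zero. Let $\Pi$ be the orthogonal projection onto its kernel $X_0$. By symmetry, $\cG'(0)+\Pi$ is injective, and hence it is an isomorphism. Thus $\cG+\Pi$ has an analytic local inverse $\Xi$. The function $\Gamma:=L\circ\Xi|_{X_0}$ is analytic on a neighborhood of $0$ in a finite-dimensional space. The inequality of Lojasiewicz \cite{Loj} provides $\alpha\in(0,\frac12]$ with
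$$|\Gamma(y)-\Gamma(0)|^{1-\alpha}\le C|\nabla\Gamma(y)|\qquad\text{for small }y\in X_0.$$
For small $z\in X$ put $z':=\Xi(\Pi z)$. As $z=\Xi(\cG(z)+\Pi z)$, we have $|z-z'|_X\le C|\cG(z)|_X$. Hence $|\cG|_X\le C|\cG(z)|_X$ on the line segment from $z$ to $z'$, and consequently
$$|L(z)-\Gamma(\Pi z)|\le C|\cG(z)|_X^2,\qquad|\nabla\Gamma(\Pi z)|\le C|\cG(z')|_X\le C|\cG(z)|_X.$$
This proves the first assertion.

Each equilibrium $z$ near $0$ satisfies $z=\Xi(\Pi z)$ and $\nabla\Gamma(\Pi z)=0$. If $z_*$ is nondegenerate, then by invariance of domain these points $\Pi z$ fill a neighborhood of $0$ in $X_0$. So $\Gamma$ is constant near $0$, and $\alpha=\frac12$ is admissible.

It remains to treat $G=0$, $J=0$. Let $(\phi,\tau)\in X_0$. We use $e_\rho=g-\theta g_\theta$ and the fact that $g-F$ is constant at $z_*$. Linearizing \eqref{grad}, we obtain
$$g_\rho\phi+g_\theta\tau={\rm const},\qquad\Theta_*\io g_\theta\phi\,dx=\tau\io e_\theta\,dx.$$
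Multiplication of the first equation by $\phi$ and integration give
$$\io g_\rho\phi^2\,dx+\frac{\tau^2}{\Theta_*}\io e_\theta\,dx=0.$$
Hence $X_0=\{0\}$. \qed

\end{document}
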